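\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\per}{\operatorname{per}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\T}{^{\mathsf T}}

\title{\bfseries Ryser's Minimum-Permanent Conjecture for Large Orders
and the Cluster Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Lambda_n^k$ be the set of $n\times n$ zero-one matrices whose row and column sums all equal $k$. Ryser conjectured that if $\Lambda_n^k$ contains incidence matrices of symmetric designs, then one of them has the least permanent in $\Lambda_n^k$.

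We prove this conjecture for all sufficiently large $n$ and all $k$, in a stronger form: every design has a smaller permanent than every matrix in $\Lambda_n^k$ that is not a design. The proof combines a polymer expansion of the permanent with a lower bound that is asymptotically attained by designs, including projective planes. As a second application, we show that for all sufficiently large $n$ the minimum of $\per(A/k)$ over $\Lambda_n^k$ is strictly decreasing in $k$. This proves a conjecture of Minc for these orders.
\end{abstract}

\section{Introduction}

\subsection{Minimum permanents and the cluster method}

For $1\le k\le n$, let $\Lambda_n^k$ be the set of $n\times n$ zero-one matrices with $k$ ones in each row and column. The permanent of such a matrix counts the perfect matchings of a $k$-regular bipartite graph. The basic lower bound is due to Schrijver, and Gurvits \cite{Gurvits} later derived it from the capacity of stable polynomials.

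\begin{theorem}[Schrijver \cite{Schrijver}]\label{thm:schrijver}
Every $A\in\Lambda_n^k$ satisfies $\per(A/k)\ge(1-1/k)^{(k-1)n}$.
\end{theorem}

Much less is known about the matrices that attain the minimum. Let $J$ be the all-ones matrix and put $\lambda=k(k-1)/(n-1)$. We call $D\in\Lambda_n^k$ a \emph{design} if
\[
DD\T=(k-\lambda)I+\lambda J,
\]
that is, if $D$ is the incidence matrix of a symmetric $(n,k,\lambda)$-design. Projective planes and Hadamard designs are the best-known examples. The following conjecture is number~5 in Minc's list of open problems on permanents \cite{Minc}.

\begin{conjecture}[Ryser]\label{conj:ryser}
If $\Lambda_n^k$ contains designs, then the minimum of the permanent over $\Lambda_n^k$ is attained at one of them.
\end{conjecture}

To our knowledge, its nontrivial cases had been verified only for small orders, by computation. We refer to the survey of Cheon and Wanless \cite{CheonWanless}. Our main result proves it for all but finitely many pairs $(n,k)$.

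\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that the following holds for all $n\ge n_0$ and $1\le k\le n$. If $D\in\Lambda_n^k$ is a design and $A\in\Lambda_n^k$ is not, then
\[
\per A>\Bigl(1+\frac1{5k^4}\Bigr)\per D .
\]
\end{theorem}

The strategy comes from the work of Zhao, Kang and Wang \cite{ZKW} on Tur\'an-good graphs. They write a count as a polymer partition function and compare two such functions with an error that is small \emph{relative to the leading difference}. The comparison therefore detects even the smallest departure from the conjectured extremal structure. A separate argument places an extremal graph in the range where the expansion converges.

In our setting the leading difference comes from $4$-cycles, and integrality makes it at least $2k^{-4}$. Only one other cluster, $K_{3,3}$, can contribute at this order, and it costs at most about $\frac{16}{9}k^{-4}$. The direct polymer expansion of the permanent does not satisfy the usual convergence criterion, so we first sum all cycles by a Gaussian change of measure.

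To place a minimizer in the range of convergence, we prove the next theorem. Let $\sigma(A)$ be the second largest singular value of $A/k$, and define
\[
\Phi(n,k)=\log\frac{n!}{n^n}+\frac n{2k}-\frac12-\frac n{12k^2}.
\]

\begin{theorem}\label{thm:lower}
If $k\ge n^{2/5}$ and $A\in\Lambda_n^k$, then
\[
\log\per(A/k)\ge\Phi(n,k)+\frac{\sigma(A)^4}{160}
-O\Bigl(n^{-1/21}\Bigl(1+\frac n{k^2}\Bigr)\Bigr).
\]
Every design $D\in\Lambda_n^k$ with $k\ge2$ satisfies $\log\per(D/k)=\Phi(n,k)+O(n^{-1/21})$.
\end{theorem}

For $k\ge\sqrt n$, this improves Theorem~\ref{thm:schrijver} by a factor of order $\sqrt n$.

Several ingredients have earlier sources. Godsil and McKay \cite{GodsilMcKay} estimated permanents of very dense matrices by integrating rook polynomials, and McKay and Wanless \cite{McKayWanless} used counts of short cycles to study the maximum permanent in that range. McCullagh \cite{McCullagh} expanded the permanent of a doubly stochastic matrix over pairs of set partitions and found a determinantal approximation. Cluster expansions were applied to the Upper Matching Conjecture by Davies, Jenssen and Perkins \cite{DJP}, and to the permanents arising from Latin rectangles by Li \cite{Li}. The proof of Theorem~\ref{thm:lower} refines Gurvits's induction \cite{Gurvits} by means of the correlation inequalities of Heilmann and Lieb \cite{HeilmannLieb}. Csikv\'ari \cite{Csikvari} used these inequalities to show that short cycles force additional matchings in vertex-transitive bipartite graphs.

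\subsection{Monotonicity in the line sum}

Define
\[
p(n,k)=\min\{\per(A/k):A\in\Lambda_n^k\}.
\]
Conjecture~6 in the same list \cite{Minc}, due to Minc, asserts that $p(n,k)$ decreases with $k$ for each fixed $n$. Wanless \cite{WanlessSixth} proved this for matrices that are sufficiently small, sufficiently sparse or sufficiently dense. Our estimates cover the whole range of $k$ once $n$ is large.

\begin{theorem}\label{thm:minc}
For every sufficiently large $n$,
\[
p(n,1)>p(n,2)>\dots>p(n,n).
\]
\end{theorem}

\subsection{Notation and organization}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $s_j(\cdot)$ for the $j$th largest singular value. We assume throughout that $n$ is sufficiently large. Implicit constants, and constants named $C$, are absolute, except that in an estimate about a fixed multigraph they may depend on that multigraph.

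For $A\in\Lambda_n^k$, put
\[
M=\frac Ak,\qquad B=M-\frac Jn,\qquad
E=AA\T-(k-\lambda)I-\lambda J,\qquad
\varepsilon=\frac{\|E\|_F^2}{k^4}.
\]
Here $\lambda$ need not be an integer. The entries of $B$ have modulus at most $1/k$. Each row and column of $B$ has sum zero and $\ell^1$-norm at most $2$. We have $\sigma:=\sigma(A)=\|B\|$. Set
\[
\beta=\|B\|_F^2=\frac nk-1,\qquad \theta=\frac\beta{n-1}\le\frac1k .
\]
If $\sigma_1,\dots,\sigma_{n-1}$ are the singular values of $B$ on $\1^\perp$, then
\begin{equation}\label{eq:gram}
BB\T=\theta\Bigl(I-\frac Jn\Bigr)+\frac E{k^2},\qquad
\sum_i(\sigma_i^2-\theta)=0,\qquad
\sum_i(\sigma_i^2-\theta)^2=\varepsilon .
\end{equation}
In particular, $A$ and $A\T$ have the same $\varepsilon$. A design has $\varepsilon=0$ and $\sigma\le k^{-1/2}$. If a design exists and $k\ge2$, then $\lambda$ is a positive integer, so
\begin{equation}\label{eq:parameters}
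n\le\lambda n=k^2-k+\lambda\le k^2 .
\end{equation}

Section~\ref{sec:polymer} expands the permanent when $\sigma$ is small. Section~\ref{sec:lower} establishes Theorem~\ref{thm:lower}. Theorems~\ref{thm:minc} and~\ref{thm:main} are proved in Sections~\ref{sec:minc} and~\ref{sec:main}.

\section{Polymer estimates}\label{sec:polymer}

In this section we assume that
\begin{equation}\label{eq:standing}
k\ge n^{2/5},\qquad \sigma\le n^{-1/100}.
\end{equation}
Let $m_j$ be the sum of the permanents of the $j\times j$ submatrices of $B$, and let $R(t)=\sum_{j=0}^n m_jt^j$ be the rook polynomial of $B$. Let $X$ have density $x^ne^{-x}/n!$ on $(0,\infty)$, so that $\E X^{-j}=(n-j)!/n!$. Expanding $\per(J/n+B)$ gives
\begin{equation}\label{eq:gamma}
\per M=\sum_{j=0}^n m_j\frac{(n-j)!}{n^{n-j}}=\frac{n!}{n^n}\,\E R(n/X).
\end{equation}

\subsection{A zero-free disc}

We use two standard tools.

\begin{lemma}[Koteck\'y--Preiss \cite{KP}; see also {\cite[Section 2.1]{ZKW}}]\label{lem:KP}
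Give each nonempty subset $S$ of a finite set $V$ an activity $\omega(S)\in\mathbb C$. Let $\Xi$ be the sum of $\prod_{S\in\Gamma}\omega(S)$ over all families $\Gamma$ of pairwise disjoint nonempty subsets. If $\sum_{S\ni v}|\omega(S)|e^{|S|}\le1$ for all $v\in V$, then $\Xi\ne0$, and the branch of $\log\Xi$ that vanishes at $\omega=0$ satisfies $|\log\Xi|\le|V|$.
\end{lemma}

\begin{lemma}[Forest formula \cite{BrydgesKennedy,AR}]\label{lem:forest}
Let $h$ be a smooth function of variables $x_{uv}$ indexed by the pairs in a finite set $S$. Then
\[
h(\1)=\sum_{F\text{ a forest on }S}\ \int_{[0,1]^{E(F)}}
\Bigl(\prod_{uv\in E(F)}\frac{\partial}{\partial x_{uv}}\Bigr)h\bigl(x^F(w)\bigr)\,dw .
\]
Here $x^F_{uv}(w)$ is the minimum of $w$ on the $uv$-path in $F$, and is zero if there is no such path. The matrix $x^F(w)$, with ones on the diagonal, is positive semidefinite.
\end{lemma}

We also need Gaussian integrals with complex covariance. A complex symmetric matrix $\Sigma$ has a Takagi factorization $\Sigma=LL\T$ with $L$ square and $\|L\|^2=\|\Sigma\|$. Suppose that $\|\Sigma\|<1/8$, and that $F$ is entire with $|F(\zeta)|e^{-\|\zeta\|^2}$ bounded. Define $\langle F\rangle_\Sigma=\E F(L\xi)$, where $\xi$ is a standard real Gaussian vector.

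By Cauchy's estimate, the moduli of the homogeneous parts of $F$ sum to at most a constant times $e^{4\|\zeta\|^2}$. We may therefore integrate term by term. Wick's formula then shows that $\langle F\rangle_\Sigma$ does not depend on $L$ and is holomorphic in $\Sigma$. It also shows that, for $u\ne v$, the derivative with respect to $\Sigma_{uv}=\Sigma_{vu}$ is $\langle\partial_u\partial_vF\rangle_\Sigma$, provided that $\partial_u\partial_vF$ obeys the same growth condition.

\begin{theorem}\label{thm:zero-free}
Let $\rho=n^{1/100000}$. On the disc $|t|\le\rho$ we have $R(t)\neq0$ and $|\log R(t)|\le3n$.
\end{theorem}

\begin{proof}
Let $V$ be the set of the $2n$ rows and columns, and put
\[
W=t\begin{pmatrix}0&B\\B\T&0\end{pmatrix},\qquad
\Sigma=W(I+W)^{-1},\qquad
f(z)=(1+z)e^{-z+z^2/2}-1 .
\]
Then $\|W\|\le n^{-0.009}$ and $\|\Sigma\|\le c:=2n^{-0.009}$. Each row of $W^j$ has $\ell^1$-norm at most $\min\{(2\rho)^j,\sqrt{2n}\,n^{-0.009j}\}$. Use the first bound for $j<100$ and the second for $j\ge100$. It follows that each row of $\Sigma$ has $\ell^1$-norm at most $N:=Cn^{0.001}$.

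Suppose first that $t$ is real. Let $\zeta=W^{1/2}\xi$, where the complex square root is taken in a real orthonormal eigenbasis. Wick's formula gives $R(t)=\E\prod_v(1+\zeta_v)$. Since $W\1=0$, we have $\sum_v\zeta_v=0$, and hence
\[
\prod_v(1+\zeta_v)=e^{-\xi\T W\xi/2}\prod_v\bigl(1+f(\zeta_v)\bigr).
\]
The substitution $\xi\mapsto(I+W)^{-1/2}\xi$ yields
\begin{equation}\label{eq:resum}
R(t)=\det(I+W)^{-1/2}\,\Xi,\qquad
\Xi=\Bigl\langle\prod_{v\in V}\bigl(1+f(\zeta_v)\bigr)\Bigr\rangle_\Sigma .
\end{equation}
Both sides are holomorphic in $t$, so \eqref{eq:resum} holds on the whole disc.

Expand the product over $V$, and apply Lemma~\ref{lem:forest} to each function
\[
h(x)=\Bigl\langle\prod_{v\in S}f(\zeta_v)\Bigr\rangle_{\Sigma[S]\circ x},
\]
where $\circ$ is the entrywise product. If $x$ is positive semidefinite with unit diagonal, Schur's inequality gives $\|\Sigma[S]\circ x\|\le c$. Thus $h$ is smooth near the compact set of such matrices. The forest formula involves no other points, so a smooth cutoff justifies its use. The integrals factor over the components of a forest. Therefore $\Xi$ is the partition function of Lemma~\ref{lem:KP}, with
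\[
\omega(S)=\sum_{F\text{ a tree on }S}\ \prod_{uv\in E(F)}\Sigma_{uv}
\int\Bigl\langle\prod_{v\in S}f^{(d_F(v))}(\zeta_v)\Bigr\rangle_{\Sigma[S]\circ x^F(w)}dw .
\]

Cauchy's estimate gives $|f^{(d)}(z)|\le Cd!\,e^{|z|^2}$ for all $d$. Since $f$ has a triple zero at the origin, we also have $|f^{(d)}(z)|\le C|z|e^{|z|^2}$ for $d\le2$. Using $|z|\le2\sqrt c\,e^{|z|^2/(8c)}$, we obtain
\[
|f^{(d)}(z)|\le Cd!\,e^{|z|^2/(4c)}\cdot
\begin{cases}\sqrt c,&d\le2,\\1,&d\ge3.\end{cases}
\]
Let $s=|S|$. At least half the vertices of a tree have degree at most two, and $\E e^{\|L\xi\|^2/(4c)}\le2^{s/2}$ in dimension $s$ when $\|L\|^2\le c$. So the integrand in $\omega(S)$ has modulus at most $(Cc^{1/4})^s\prod_vd_F(v)!$.

For $s\ge2$, there are $(s-2)!/\prod_v(d_v-1)!$ trees on $[s]$ with degrees $(d_v)$. There are at most $4^s$ degree sequences, and each has $\prod_vd_v\le2^s$. Hence $\sum_F\prod_vd_F(v)!\le8^s(s-1)!$, which also holds for $s=1$. Now fix the image $v\in V$ of the label $1$, sum over the other images from the leaves inward, and divide by the $(s-1)!$ labelings. This gives
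\[
\sum_{S\ni v,\ |S|=s}|\omega(S)|\le(Cc^{1/4}N)^s\le(Cn^{-0.001})^s .
\]
Lemma~\ref{lem:KP} applies, and $|\log\Xi|\le2n$. Finally, $\log\det(I+W)=\sum_i\log(1-t^2\sigma_i^2)$ has modulus at most $n$.
\end{proof}

\subsection{Transfer to permanents}

A \emph{diagram} is a bipartite multigraph $G$ with a specified row side and column side. Define
\[
\hom(G,B)=\sum_{\varphi:V(G)\to[n]}\ \prod_{uv\in E(G)}B_{\varphi(u)\varphi(v)},
\]
where $u$ denotes the end on the row side. If $G$ has a vertex of degree one, then $\hom(G,B)=0$. For connected $G$, let $g(G)=e(G)-v(G)+1$.

Suppose that $U\subseteq V(G)$ meets every component, and fix $\varphi$ on $U$. Then the sum over the remaining values satisfies
\begin{equation}\label{eq:pinned}
\sum_{\varphi}\prod_{uv\in E(G)}|B_{\varphi(u)\varphi(v)}|
=O\bigl(k^{-(e(G)-v(G)+|U|)}\bigr).
\end{equation}
To see this, take a spanning forest rooted at $U$, bound each other edge by $1/k$, and sum from the leaves inward. In particular, $\hom(G,B)=O(nk^{-g(G)})$ for connected $G$.

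The number $j!\,m_j$ is the sum of $\prod_{s\le j}B_{\phi(s)\phi'(s)}$ over pairs of injections $\phi,\phi':[j]\to[n]$. Apply M\"obius inversion on the partition lattice to each injection. A pair of partitions of $[j]$ is the same thing as a diagram with $j$ labeled edges and no isolated vertices. The exponential formula therefore gives the power series identity
\begin{equation}\label{eq:diagrams}
\log R(t)=\sum_{G}\mu(G)\hom(G,B)\,t^{e(G)},\qquad
\mu(G)=\frac{\prod_v(-1)^{d(v)-1}(d(v)-1)!}{|\operatorname{Aut}G|}.
\end{equation}
The sum is over isomorphism classes of connected diagrams with at least one edge. Automorphisms preserve the sides and may permute parallel edges. For example,
\begin{equation}\label{eq:coefficients}
\mu(C_{2j})=\frac1{2j},\qquad \mu(K_{3,3})=\frac{2^6}{3!\,3!}=\frac{16}9 .
\end{equation}

Let $P_A(t)$ be the part of \eqref{eq:diagrams} with $e(G)\le K$, where $K$ is a sufficiently large absolute constant. Put $\eta=n^{-1/8}$.

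\begin{theorem}\label{thm:expansion}
With $t=n/X$,
\begin{equation}\label{eq:window}
\per M=\bigl(1+O(n^{-10})\bigr)\frac{n!}{n^n}\,
\E\bigl[e^{P_A(t)}\,\1_{\{|t-1|\le\eta\}}\bigr].
\end{equation}
For $|t-1|\le\eta$,
\begin{equation}\label{eq:P}
P_A(t)=\frac{\beta t^2}2+\frac\varepsilon4-\frac{7\beta^2+8\beta}{12n}
+O\Bigl((\sigma+\eta)\Bigl(\varepsilon+\frac n{k^2}\Bigr)\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:zero-free}, the $j$th coefficient of $\log R$ has modulus at most $3n\rho^{-j}$. Hence $K$ can be chosen so that $\log R(t)=P_A(t)+O(n^{-10})$ for complex $|t|\le10$. Trees contribute nothing, so $P_A(t)=O(n/k)=O(n^{3/5})$ on this disc.

The maximum principle applied to $R(t)/t^n$ gives $|R(t)|\le(t/10)^ne^{O(n^{3/5})}$ for $t>10$. Since $\E t^n=n^n/n!\le e^n$, this range contributes $O(e^{-n})$ to the expectation in \eqref{eq:gamma}. The event $|t-1|>\eta$ has probability $e^{-\Omega(n^{3/4})}$, while the expectation in \eqref{eq:window} is at least $e^{-O(n^{3/5})}$. This proves \eqref{eq:window}.

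For \eqref{eq:P}, consider connected diagrams of minimum degree at least two. Those with $g\ge3$ contribute $O(n/k^3)$. Those with $g=1$ are cycles. We have $\hom(C_2,B)=\beta$ and $\hom(C_4,B)=\beta^2/(n-1)+\varepsilon$, and the value for a longer cycle is at most $\sigma^2\hom(C_4,B)$.

Let $g=2$. A path of length $l\ge1$ corresponds to a matrix with entries $O(1/k)$, operator norm at most $\sigma^l$ and Frobenius norm at most $\sigma^{l-1}\sqrt\beta$. By Cauchy--Schwarz, every theta graph other than the triple edge contributes $O(\sigma n/k^2)$. The triple edge has $\mu=2/3$ and $\hom=\beta(\beta-1)/n$.

The other diagrams with $g=2$ consist of cycles of lengths $2i$ and $2j$ joined by a path of length $l\ge0$. The diagonal entries of $(BB\T)^i$ and $(B\T B)^i$ lie in $[0,\sigma^{2i-2}/k]$. So such a diagram has $|\hom|\le\sigma^{2i+2j-4+l}n/k^2$. This is $O(\sigma n/k^2)$ unless $i=j=1$ and $l=0$. There are two diagrams of this last kind, each with $\mu=-3/4$ and $\hom=\beta^2/n$. Adding the contributions gives \eqref{eq:P}.
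\end{proof}

\begin{corollary}\label{cor:upper}
If $k\ge n^{2/5}$ and $\sigma\le\eta$, then
\[
\log\per M\le\Phi(n,k)+\frac\varepsilon4
+O\Bigl(\eta\Bigl(1+\varepsilon+\frac n{k^2}\Bigr)\Bigr).
\]
\end{corollary}

\begin{proof}
Write $X=n(1+s)$. When $|t-1|\le\eta$, we have $|s|\le2\eta$ and $(t^2-1)/2\le-s+2s^2$. By Stirling's bound, the density of $s$ in this range is at most $\sqrt{n/2\pi}\,e^{-(1-2\eta)ns^2/2}$. Since $4\beta\le\eta n$,
\[
\E\bigl[e^{\beta(t^2-1)/2}\1_{\{|t-1|\le\eta\}}\bigr]
\le\sqrt{\frac n{2\pi}}\int_{\mathbb R}e^{-\beta s-(1-3\eta)ns^2/2}\,ds
=\frac{e^{\beta^2/(2n(1-3\eta))}}{\sqrt{1-3\eta}} .
\]
Combine this with Theorem~\ref{thm:expansion}, using $\beta^2/n=n/k^2+O(1/k)$ and $\beta/n\le1/k$.
\end{proof}

\section{Monomer correlations and the lower bound}\label{sec:lower}

No assumption on $\sigma$ is made in this section.

\subsection{A correlation inequality}

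Consider a complete bipartite graph with positive edge weights $W_{uv}$ and nonnegative vertex weights $z_u$. Put $W_{uv}=0$ when $u$ and $v$ lie on the same side. The weight of a matching is the product of the weights of its edges and of its uncovered vertices. For a list $U$ of vertices, let $Z_U$ be the total weight of the matchings of the graph obtained by deleting $U$. Set $Z_U=0$ if the list has a repetition, and write $Z=Z_\varnothing$. For $u\notin U$,
\begin{equation}\label{eq:recurrence}
Z_U=z_uZ_{Uu}+\sum_wW_{uw}Z_{Uuw}.
\end{equation}
Assume that $Z_U>0$ for every set $U$ of at most three vertices. Define
\begin{gather*}
r_{uv}=\frac{ZZ_{uv}}{Z_uZ_v},\qquad
r_{uvw}=\frac{Z^2Z_{uvw}}{Z_uZ_vZ_w},\qquad
c_{uv}=r_{uv}-1,\qquad \kappa_{uv}=|c_{uv}|,\\
\tau_{uvw}=r_{uvw}-1-c_{uv}-c_{uw}-c_{vw},\\
\pi_u=\frac{z_uZ_u}Z,\qquad
x_{uv}=\frac{W_{uv}Z_{uv}}Z,\qquad
y_{uv}=\frac{W_{uv}Z_uZ_v}{Z^2},\qquad
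\ell_u=\sum_vy_{uv}\kappa_{uv}.
\end{gather*}
Thus $\kappa_{uu}=1$ and $x_{uv}=r_{uv}y_{uv}$. The number $x_{uv}$ is the probability that the weighted random matching contains $uv$, and $\pi_u+\sum_vx_{uv}=1$.

Part (i) below is due to Heilmann and Lieb \cite{HeilmannLieb}. Part (ii) is a discriminant inequality of a kind familiar from the theory of stable polynomials; compare \cite{Branden}.

\begin{lemma}\label{lem:correlation}
The following statements hold.
\begin{enumerate}
\item[(i)] If $u,v$ lie on the same side, then $c_{uv}\le0$. Otherwise $c_{uv}\ge0$. Consequently $\ell_u=1-\pi_u-\sum_vy_{uv}\le1$.
\item[(ii)] For all $u,v,w$, we have $\tau_{uvw}^2\le4\kappa_{uv}\kappa_{uw}\kappa_{vw}$.
\item[(iii)] If $u\ne v$, then
\[
\bigl(1-\sqrt{\ell_u}\bigr)^2\kappa_{uv}\le\sum_wy_{uw}\kappa_{wv}
\le\bigl(1+\sqrt{\ell_u}\bigr)^2\kappa_{uv}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\ne v$, \eqref{eq:recurrence} gives
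\[
Z_uZ_v-ZZ_{uv}=-W_{uv}Z_{uv}^2-\sum_{w\ne v}W_{uw}\bigl(Z_{uw}Z_{uv}-Z_uZ_{uwv}\bigr).
\]
By induction on the number of vertices, the left side is nonnegative when $u,v$ lie on the same side and nonpositive otherwise. This proves (i). Note that this sign rule holds for arbitrary real vertex weights.

If an index is repeated, (ii) is an equality. Otherwise, add $sZ/Z_w$ to $z_w$, where $s$ is real. The new value of $Z_uZ_v-ZZ_{uv}$, divided by the old value of $Z_uZ_v$, is
\[
(1+sr_{uw})(1+sr_{vw})-(1+s)(r_{uv}+sr_{uvw})
=s^2c_{uw}c_{vw}-s(1+s)\tau_{uvw}-(1+s)^2c_{uv}.
\]
This quadratic form in $(s,1+s)$ does not change sign. Its discriminant is therefore nonpositive, which gives (ii).

For (iii), take $U=\{v\}$ in \eqref{eq:recurrence} and divide by $Z_v$ to obtain $1=\pi_ur_{uv}+\sum_wy_{uw}r_{uvw}$. Subtracting $1=\pi_u+\sum_wy_{uw}r_{uw}$ gives
\[
(1-\ell_u)c_{uv}+\sum_wy_{uw}c_{wv}+\sum_wy_{uw}\tau_{uvw}=0 .
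\]
Let $S=\sum_wy_{uw}\kappa_{wv}$. The first two terms have opposite signs. Hence (ii) and Cauchy--Schwarz give $|(1-\ell_u)\kappa_{uv}-S|\le2\sqrt{\ell_u\kappa_{uv}S}$. Equivalently,
\[
\bigl(\sqrt S-\sqrt{\ell_u\kappa_{uv}}\bigr)^2\le\kappa_{uv}
\le\bigl(\sqrt S+\sqrt{\ell_u\kappa_{uv}}\bigr)^2,
\]
and (iii) follows.
\end{proof}

\subsection{Removing one column}

Let $k\ge n^{2/5}$ and put $\delta=k^{-1/8}$. We use $i,j$ for rows and $a,b$ for columns. Let $M_a$ be column $a$ of $M$. For a set $T$ of columns, let $M_T$ be the corresponding submatrix, and let $d_T(i)$ be the number of nonzero entries in its $i$th row. Put
\[
m=n-|T|,\qquad q=\frac{|T|}n,\qquad
Q_T(z)=\prod_{a\in T}\Bigl(\sum_iM_{ia}\frac\partial{\partial z_i}\Bigr)\,z_1\cdots z_n .
\]
This polynomial counts the weighted matchings that cover $T$, where an uncovered row $i$ has weight $z_i$. It is homogeneous of degree $m$, and it is nonzero because $\per M>0$.

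Differentiation in a nonnegative direction preserves real stability. Hence, for every positive $z$ and real $u$, the polynomial $s\mapsto Q_T(z+su)$ has only real zeros (see \cite{Gurvits}). In particular, for $a\in T$,
\begin{equation}\label{eq:roots}
Q_{T-a}\Bigl(z+s\,\frac{Q_{T-a}(z)}{Q_T(z)}M_a\Bigr)
=Q_{T-a}(z)\prod_{l=1}^{m+1}(1+s\alpha_l),
\qquad \alpha_l\ge0,\quad\sum_l\alpha_l=1 .
\end{equation}
Define
\[
\gamma_a(s)=\log s-\sum_l\log(1+s\alpha_l),\qquad
\gamma_a=\max\{\gamma_a(1),\gamma_a(1+1/k)\},\qquad
g_k=-1+\frac1{2k}+\frac1{6k^2}.
\]

\begin{theorem}\label{thm:step}
If $\delta^{-7}\le m<n$, then for every positive $z$,
\[
\sum_{a\in T}\gamma_a\ge|T|g_k
+\frac12\Bigl(q^2+\frac{q^3n}{m+1}-\sum_i\frac{d_T(i)^2}{k^4}\Bigr)
+\frac{s_2(M_T)^4}{80}-O\Bigl(\frac{\delta n}m+\frac{\delta n}{k^2}\Bigr).
\]
\end{theorem}

\begin{proof}
Apply the preceding subsection to the graph formed by all rows and the columns in $T$. Row $i$ has weight $z_i$ and each column has weight zero. The edge weights are the entries of $M_T$, with zeros replaced by $\iota>0$. We use these weights also in $Q_T$ and $Q_{T-a}$, so that $Z=Q_T(z)$ and $Z_a=Q_{T-a}(z)$. The positivity assumption holds because $m\ge3$.

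Both $\gamma_a$ and $x_{ia}$ are continuous at $\iota=0$, and $x_{ia}\to0$ when $A_{ia}=0$. We let $\iota\to0$ at the end, and omit from \eqref{eq:ell} below a term that vanishes in this limit.

When a column $a\in T$ is under discussion, a prime refers to the graph with $a$ deleted. For vectors supported on one side of that graph, write $[\xi,\xi']=\sum_{u,v}\kappa'_{uv}\xi_u\xi'_v$. Let $\xi$ be a real vector on the rows, and factor $Q_{T-a}$ along the direction $(\xi_iZ_a/Z_{ia})_i$ as in \eqref{eq:roots}. The resulting $m+1$ real numbers have sum $\sum_i\xi_i$ and sum of squares $[\xi,\xi]$. Thus
\begin{equation}\label{eq:psd}
[\xi,\xi]\ge\frac1{m+1}\Bigl(\sum_i\xi_i\Bigr)^2 .
\end{equation}
Expanding $Z_i$ at $a$ by \eqref{eq:recurrence} gives
\begin{equation}\label{eq:cavity}
1-\frac1{r_{ia}}=\sum_jx_{ja}\kappa'_{ij}=x_{ia}+o_{ia},
\qquad o_{ia}:=\sum_{j\ne i}x_{ja}\kappa'_{ij}.
\end{equation}
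Hence $\ell_u$ is the sum of $x_{ia}(x_{ia}+o_{ia})$ over the edges $ia$ at $u$. In particular, $\ell_a=[x_a,x_a]=\sum_l\alpha_l^2$, where $x_a=(x_{ia})_i$.

Give the edge $ia$ the \emph{excess} $(x_{ia}-M_{ia})^2+x_{ia}o_{ia}$. Let $\psi_u$ be the total excess of the edges at $u$, and let $\Psi$ be the total excess of all edges. Then
\begin{equation}\label{eq:ell}
\ell_a=\frac1k+\psi_a,\qquad
\ell_i\le(1+\delta)\frac{d_T(i)}{k^2}+\frac{2\psi_i}\delta,\qquad
\ell_u\le\frac2k+2\psi_u .
\end{equation}
Call $u$ \emph{good} if $\psi_u\le\delta^6$, and \emph{bad} otherwise. A good vertex has $\ell_u\le4\delta^6$.

\medskip\noindent\emph{Step 1: from $\gamma_a$ to the excess.}
For $s>0$,
\begin{equation}\label{eq:taylor}
\gamma_a(s)\ge\log s-s+\frac{s^2}2\ell_a-\frac{s^3}3\sum_l\alpha_l^3 .
\end{equation}
If $a$ is bad, take $s=1$. Since $\sum_l\alpha_l^3\le\ell_a$ and $\psi_a>k^{-3/4}$, we get $\gamma_a\ge-1+\ell_a/6\ge g_k+\psi_a/10$.

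If $a$ is good, let $Y_{ij}=(x_{ia}x_{ja}\kappa'_{ij})^{1/2}$. Then $\|Y-\diag M_a\|_F^2=\psi_a$. The third logarithmic derivative of \eqref{eq:roots} at $s=0$ is
\[
2\sum_l\alpha_l^3=\sum_{i,j,j'}x_{ia}x_{ja}x_{j'a}\tau'_{ijj'} .
\]
Lemma~\ref{lem:correlation}(ii) and the triangle inequality for the Schatten $3$-norm give
\[
\sum_l\alpha_l^3\le\tr Y^3\le\bigl(k^{-2/3}+\sqrt{\psi_a}\bigr)^3
\le\frac{1+O(\delta)}{k^2}+O(\delta^{-2}\psi_a^{3/2})
\le\frac{1+O(\delta)}{k^2}+O(\delta\psi_a).
\]
Taking $s=1+1/k$ in \eqref{eq:taylor}, we obtain $\gamma_a\ge g_k+\psi_a/2-O(\delta\psi_a+\delta/k^2)$.

If $\Psi>40n/m$, these bounds give $\sum_a\gamma_a\ge|T|g_k+2n/m-O(\delta n/k^2)$, which implies the theorem. So assume that $\Psi\le40n/m$. There are then at most $2\Psi\delta^{-6}=O(\delta n)$ bad vertices. With $\mathbf X=(x_{ia})$, we have
\begin{equation}\label{eq:step1}
\sum_a\gamma_a\ge|T|g_k+\frac12\sum_{a\text{ good}}\sum_ix_{ia}o_{ia}
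+\frac{\|\mathbf X-M_T\|_F^2}{10}-O\Bigl(\frac{\delta n}m+\frac{\delta n}{k^2}\Bigr).
\end{equation}

\medskip\noindent\emph{Step 2: deleting a good column.}
Let $a$ be good. By \eqref{eq:psd}, Cauchy--Schwarz applies to \eqref{eq:cavity} and gives $x_{ia}+o_{ia}\le\sqrt{\ell_a}$. Hence every row $i$ satisfies
\begin{equation}\label{eq:kappa}
\kappa_{ia}\le2(x_{ia}+o_{ia})=O(\delta^3).
\end{equation}
Lemma~\ref{lem:correlation}(iii) then gives $\kappa_{ba}=O(\delta^3)$ for every good column $b\ne a$.

For $u,v\ne a$ we have $\pi'_u=\pi_ur_{ua}$ and $y'_{uv}=y_{uv}r_{ua}r_{va}$. Since $r_{aa}=0$,
\[
1-\ell'_u=r_{ua}\Bigl(1-\ell_u+\sum_vy_{uv}c_{va}\Bigr).
\]
For a column, the last sum is nonnegative. For a row $i$, it is at least $-(1+\sqrt{\ell_i})^2\kappa_{ia}$ by Lemma~\ref{lem:correlation}(iii). Therefore
\begin{equation}\label{eq:ellprime}
\ell'_b\le\ell_b+\kappa_{ba},\qquad
\ell'_i\le\bigl(\sqrt{\ell_i}+(1+\sqrt{\ell_i})\kappa_{ia}\bigr)^2
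\le(1+\delta)\ell_i+\frac{8\kappa_{ia}^2}\delta .
\end{equation}
In particular, $\ell'_u=O(\delta^3)$ for every good $u\ne a$.

Let $\widetilde{\mathbf X}=(\tilde x_{ia})$ be obtained from $\mathbf X$ by replacing the bad rows and columns with zeros. The estimates above give $y'_{uv}\ge(1-C\delta)\tilde x_{uv}$. Applying Lemma~\ref{lem:correlation}(iii) in the graph without $a$, we obtain
\[
\kappa'_{uv}\ge(1-C\delta)\sum_{w\ne a}\tilde x_{uw}\kappa'_{wv}\qquad(u\ne v),
\]
which is trivially true for bad $u$. Let $\xi^u=(\tilde x_{uw})_{w\ne a}$. Apply this inequality at both ends of a pair of distinct vertices on the same side, and apply it once in the definition of $\ell'_u$. We get
\begin{equation}\label{eq:walk}
\kappa'_{uv}\ge(1-C\delta)[\xi^u,\xi^v],\qquad
\ell'_u\ge(1-C\delta)[\xi^u,\xi^u].
\end{equation}

\medskip\noindent\emph{Step 3: expanding the correlations.}
Let $H$ be $\widetilde{\mathbf X}\T\widetilde{\mathbf X}$ with its diagonal replaced by zeros. For good $a$, its $a$th row is $h=\sum_i\tilde x_{ia}\xi^i$. By \eqref{eq:walk},
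\[
\sum_ix_{ia}o_{ia}\ge\sum_{i\ne j}\tilde x_{ia}\tilde x_{ja}\kappa'_{ij}
\ge(1-C\delta)\Bigl([h,h]-\sum_i\tilde x_{ia}^2[\xi^i,\xi^i]\Bigr).
\]
Put $\xi=\sum_bh_b\xi^b$ and $\nu_a=\sum_j\xi_j$. Apply \eqref{eq:walk} to the off-diagonal terms of $[h,h]$, and then use $[\xi^b,\xi^b]=O(\delta^3)$ and \eqref{eq:psd}. This gives
\[
[h,h]\ge\|h\|^2+(1-C\delta)\Bigl([\xi,\xi]-\sum_bh_b^2[\xi^b,\xi^b]\Bigr)
\ge(1-C\delta)\Bigl(\|h\|^2+\frac{\nu_a^2}{m+1}\Bigr).
\]

We next bound the terms subtracted in the first display of this step. By \eqref{eq:kappa},
\[
\sum_i\tilde x_{ia}^2\kappa_{ia}^2\le8\sum_ix_{ia}^4+8\psi_a^2=O(k^{-3}+\psi_a^2).
\]
Also $\sum_a\tilde x_{ia}^2\le\ell_i$. For a good row, \eqref{eq:ell} gives $\ell_i^2\le(1+C\delta)d_T(i)^2/k^4+O(\delta\psi_i)$. Thus \eqref{eq:ellprime} and \eqref{eq:walk} imply
\begin{align*}
\sum_{a\text{ good}}\sum_i\tilde x_{ia}^2[\xi^i,\xi^i]
&\le(1+C\delta)\sum_{i\text{ good}}\ell_i^2+O\Bigl(\frac n{\delta k^3}+\delta\Psi\Bigr)\\
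&\le\sum_i\frac{d_T(i)^2}{k^4}+O\Bigl(\frac{\delta n}m+\frac{\delta n}{k^2}\Bigr).
\end{align*}
Setting $\nu_a=0$ for bad $a$, we conclude that
\begin{equation}\label{eq:step3}
\sum_{a\text{ good}}\sum_ix_{ia}o_{ia}
\ge(1-C\delta)\Bigl(\|H\|_F^2+\frac{\sum_a\nu_a^2}{m+1}\Bigr)
-\sum_i\frac{d_T(i)^2}{k^4}-O\Bigl(\frac{\delta n}m+\frac{\delta n}{k^2}\Bigr).
\end{equation}

\medskip\noindent\emph{Step 4: the main terms.}
All row and column sums of $\widetilde{\mathbf X}$ and of $H$ are at most $1$. The entries of $\widetilde{\mathbf X}$ sum to $qn-O(\delta n)$, and the diagonal entries of $\widetilde{\mathbf X}\T\widetilde{\mathbf X}$ are at most $4\delta^6$. Hence
\[
\sum_a\nu_a=\1\T H\widetilde{\mathbf X}\T\1\ge\1\T H\1-O(\delta n)
\ge\|\widetilde{\mathbf X}\1\|^2-O(\delta n)\ge q^2n-O(\delta n).
\]
Cauchy--Schwarz over the $qn$ columns gives $\sum_a\nu_a^2\ge q^3n-O(\delta n)$.

Testing on constant vectors gives $s_1(\widetilde{\mathbf X})^2\ge q-O(\delta)$. By Weyl's inequality,
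\[
\|H\|_F^2\ge q^2+s_2(\widetilde{\mathbf X})^4-O(\delta).
\]
Finally, $\|\widetilde{\mathbf X}-M_T\|_F^2\le\|\mathbf X-M_T\|_F^2+2\Psi/(\delta^6k)$. Since $s_2(M_T)\le1$, Weyl's inequality also gives
\[
s_2(M_T)^4\le8s_2(\widetilde{\mathbf X})^4+8\|\mathbf X-M_T\|_F^2+O(\delta n/m).
\]
Substituting these three estimates into \eqref{eq:step3} and \eqref{eq:step1} proves the theorem.
\end{proof}

\subsection{The capacity induction}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\capa(T)$ be the infimum of $Q_T(z)/\prod_{b\notin T}t_b$ over positive numbers $t_b$ and positive vectors $z\ge\sum_{b\notin T}t_bM_b$. Then $\capa([n])=\per M$. Since $M$ is doubly stochastic, the AM--GM inequality gives $\capa(\varnothing)\ge1$.

Let $z$ and $(t_b)$ be admissible for $T$, let $a\in T$, and let $s>0$. Take $t_a=sQ_{T-a}(z)/Q_T(z)$ and replace $z$ by $z+t_aM_a$. By \eqref{eq:roots},
\begin{equation}\label{eq:capacity}
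\log\frac{Q_T(z)}{\prod_{b\notin T}t_b}\ge\log\capa(T-a)+\gamma_a(s).
\end{equation}
Let $L_m$ be the mean of $\log\capa(T)$ over all $T$ of size $n-m$. We bound $L_m-L_{m+1}$ by averaging \eqref{eq:capacity} over $a$, taking the infimum, and then averaging over $T$.

By AM--GM, $\gamma_a(s)\ge\log s-(m+1)\log(1+s/(m+1))$. Optimizing in $s$ gives Gurvits's bound
\[
L_m-L_{m+1}\ge G_m:=m\log\frac m{m+1},
\]
where $G_0=0$. We use this for $m<\delta^{-7}$. Note that $\sum_{m<n}G_m=\log(n!/n^n)$ and $G_m=-1+\frac1{2(m+1)}+O(m^{-2})$.

For $m\ge\delta^{-7}$ we use Theorem~\ref{thm:step}. If $T$ is uniform among the sets of its size, then $\E d_T(i)^2\le q^2k^2+k$. Let $v_a\in\mathbb R^2$ consist of the coordinates of $M_a$ along two leading left singular vectors of $M$. Then $\|v_a\|^2\le1/k$ and $\sum_{a\in[n]}v_av_a\T=\diag(1,\sigma^2)$, so
\[
\E\Bigl\|\sum_{a\in T}v_av_a\T-q\diag(1,\sigma^2)\Bigr\|_F^2
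\le\sum_{a\in[n]}\|v_a\|^4\le\frac2k .
\]
The min--max principle gives $\E s_2(M_T)^2\ge q\sigma^2-\sqrt{2/k}$, and hence $\E s_2(M_T)^4\ge q^2\sigma^4-O(\delta)$. Divide the bound in Theorem~\ref{thm:step} by $|T|=qn$, and use $(1-q^2)/(m+1)\le(1+q)/n$. We obtain
\begin{align*}
L_m-L_{m+1}\ge{}&G_m+\frac1{2k}-\frac1{2n}+\frac1{6k^2}-\frac q{2k^2}+\frac{q\sigma^4}{80n}\\
&-O\Bigl(\frac1{m^2}+\frac\delta{n-m}\Bigl(\frac nm+\frac n{k^2}\Bigr)\Bigr).
\end{align*}
Now sum over $m$. We have $\sum_{m<n}q=(n+1)/2$, and the terms missing for $m<\delta^{-7}$ total $O(\delta^{-7}/k)=O(\delta)$. Therefore
\[
\log\per M=L_0\ge\Phi(n,k)+\frac{\sigma^4}{160}
-O\Bigl(\delta\Bigl(1+\frac n{k^2}\Bigr)\log n\Bigr).
\]
Since $\delta\le n^{-1/20}$, the first assertion follows. For a design, \eqref{eq:parameters} and Corollary~\ref{cor:upper} give the matching upper bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:minc}}\label{sec:minc}

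Designs do not exist for most parameters, so we use circulant matrices for the upper bound.

\begin{lemma}\label{lem:circulant}
If $n$ is sufficiently large and $n^{2/5}\le k\le n$, then some matrix in $\Lambda_n^k$ has $\sigma\le n^{-1/8}$ and $\varepsilon\le3n/(2k^2)$.
\end{lemma}

\begin{proof}
Take the circulant matrix of a uniformly random $k$-subset $U$ of $\mathbb Z_n$. Hoeffding's inequality for sampling without replacement, applied to each nontrivial character sum, gives $\sigma=O(\sqrt{(\log n)/k})$ with probability $1-o(1)$.

For $d\ne0$, the variable $\lambda_d=|U\cap(U+d)|$ has mean $\lambda$, and $\|E\|_F^2=n\sum_{d\ne0}(\lambda_d-\lambda)^2$. Put $p=k/n$. For $j\le4$, a given $j$-set lies in $U$ with probability $p_j=p^j\bigl(1-\binom j2(1-p)/k+O(k^{-2})\bigr)$. If $2d\ne0$, then
\[
\operatorname{Var}\lambda_d=np_2+2np_3+n(n-3)p_4-n^2p_2^2=np^2(1-p)^2+O(p).
\]
If $2d=0$, then $\operatorname{Var}\lambda_d\le2\lambda$ because $p_4\le p_2^2$. Thus $\E\varepsilon\le(1+o(1))n/k^2$. By Markov's inequality, the required bound on $\varepsilon$ holds with probability at least $1/3-o(1)$.
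\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minc}]
We show that $p(n,k)>p(n,k+1)$ in three ranges of $k$.

First let $n^{2/5}\le k<n$, and take $A'\in\Lambda_n^{k+1}$ from Lemma~\ref{lem:circulant}. Since $\Phi(n,k)-\Phi(n,k+1)=(\frac12+o(1))n/k^2$, Corollary~\ref{cor:upper} gives
\begin{equation}\label{eq:competitor}
\log\per\frac{A'}{k+1}\le\Phi(n,k)-\Bigl(\frac18-o(1)\Bigr)\frac n{k^2}+O(n^{-1/8}).
\end{equation}
Suppose that $A\in\Lambda_n^k$ has $\per(A/k)\le\per(A'/(k+1))$. By Theorem~\ref{thm:lower} and \eqref{eq:competitor}, $\sigma(A)^4=O(n^{-1/21})$. So both matrices satisfy \eqref{eq:standing}. Their values of $\beta$ differ by $n/(k(k+1))$. Hence \eqref{eq:P} gives, uniformly for $|t-1|\le\eta$,
\[
P_A(t)-P_{A'}(t)\ge\Bigl(\frac12-\frac38-o(1)\Bigr)\frac n{k^2}
+\Bigl(\frac14-o(1)\Bigr)\varepsilon(A)\ge\frac1{10n}.
\]
By \eqref{eq:window}, this contradicts the choice of $A$.

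Next let $k_0\le k<n^{2/5}$, where $k_0$ is a large absolute constant. Write $n$ as a sum of integers $n_i\in[k^{5/2}/3,k^{5/2}]$. Let $A'$ be the direct sum of the matrices in $\Lambda_{n_i}^{k+1}$ supplied by Lemma~\ref{lem:circulant}. Apply \eqref{eq:competitor} to each block. Since $\log n_i=o(n_i/k^2)$ as $k\to\infty$, a sufficiently large $k_0$ ensures that
\[
\log p(n,k+1)\le\log\per\frac{A'}{k+1}<-n+\frac n{2k}
\le n(k-1)\log\Bigl(1-\frac1k\Bigr).
\]
The last expression is at most $\log p(n,k)$ by Theorem~\ref{thm:schrijver}.

Finally, Wanless \cite{WanlessAddendum} proved that $p(n,k)^{1/n}\to(1-1/k)^{k-1}$ as $n\to\infty$ for each fixed $k$. (For $k\le2$ this is immediate, since $p(n,1)=1$ and $p(n,2)=2^{1-n}$.) The limit is strictly decreasing in $k$, which settles the finitely many values $k<k_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $D\in\Lambda_n^k$ be a design, and let $A\in\Lambda_n^k$ be a matrix that is not a design. Then $k\ge2$, so \eqref{eq:parameters} holds. Unless stated otherwise, $B,E,\varepsilon,\sigma$ refer to $A$. Put $B_D=D/k-J/n$.

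The matrix $E$ is nonzero, symmetric and integral, with zero diagonal and zero row sums. These conditions cannot hold if at most three rows are nonzero. Each nonzero row has at least two nonzero entries. Therefore
\begin{equation}\label{eq:integrality}
\varepsilon\ge\frac8{k^4},\qquad \sum_{x,y}|E_{xy}|\le\varepsilon k^4 .
\end{equation}
The same statements hold for $A\T$. When we argue at one side of a diagram, the other side is handled by transposition.

\subsection{Comparison of clusters}

For a diagram $G$, let $\Delta(G)=\hom(G,B)-\hom(G,B_D)$.

\begin{lemma}\label{lem:comparison}
Suppose that $\sigma\le n^{-1/100}$. Then
\[
\Delta(C_4)=\varepsilon,\qquad
-\Bigl(\frac18+o(1)\Bigr)\varepsilon\le\Delta(K_{3,3})\le O(\varepsilon),
\]
and $\Delta(G)=o(\varepsilon)$ for every other fixed connected diagram $G$, uniformly in $k$, $A$ and $D$.
\end{lemma}

\begin{proof}
We use induction on $e(G)$. For a given number of edges, we treat the cases in the order below. If $G$ is a single vertex or has a vertex of degree one, then $\Delta(G)=0$. So assume that its minimum degree is at least two.

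A \emph{reduced term} is an expression $\alpha n^{1-s}\hom(G',\cdot)$, where $G'$ has $s$ components and fewer edges than $G$, and where $\alpha=O(1/k)$ depends only on $n$ and $k$. Each component has $\hom=O(n)$ by \eqref{eq:pinned}, and has $\Delta=O(\varepsilon)$ by induction. So the values of a reduced term at $B$ and at $B_D$ differ by $O(\varepsilon/k)$.

\medskip\noindent\emph{Case 1: $G$ has parallel edges.}
Every entry $b$ of $B$ or $B_D$ satisfies
\[
b^2=\Bigl(\frac1k-\frac2n\Bigr)b+\frac1n\Bigl(\frac1k-\frac1n\Bigr).
\]
This expresses $\hom(G,\cdot)$ as a sum of two reduced terms. From now on $G$ is simple.

\medskip\noindent\emph{Case 2: $G=C_{2j}$.}
By \eqref{eq:gram},
\[
\Delta(G)=\sum_i\bigl(\sigma_i^{2j}-\theta^j-j\theta^{j-1}(\sigma_i^2-\theta)\bigr).
\]
This equals $\varepsilon$ for $j=2$. Since $\theta\le\sigma^2$, it is $O(\sigma^2\varepsilon)$ for $j\ge3$.

\medskip\noindent\emph{Case 3: $g=g(G)\ge2$ and $G$ has a vertex $w$ of degree two.}
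Let $u,v$ be the neighbors of $w$. Summing over the image of $w$ produces an entry of $\Theta+E/k^2$, where $\Theta=\theta(I-J/n)$. The matrix $\Theta$ gives two reduced terms. By \eqref{eq:pinned}, applied to $G-w$ with $u,v$ fixed, the term containing $E$ is
\[
O\Bigl(k^{-2-g}\sum_{x,y}|E_{xy}|\Bigr)=O(\varepsilon k^{2-g}).
\]
For $D$ this term is zero. This settles $g\ge3$.

If $g=2$, then $G$ has nonadjacent vertices $w,w'$ of degree two such that $G-w$ and $G-w'$ are both connected. In a theta graph take them on different paths, and otherwise take one on each cycle. Let $u',v'$ be the neighbors of $w'$, and sum over the images of $w$ and $w'$. By inclusion--exclusion, $\hom(G,B)$ is a sum of reduced terms and one term containing the factor $k^{-4}E_{\varphi(u)\varphi(v)}E_{\varphi(u')\varphi(v')}$.

Bound the product of these two entries by the mean of their squares. For the first square, apply \eqref{eq:pinned} to $G-w-w'$ with $u,v$ fixed. These two vertices meet every component because $G-w'$ is connected, and the resulting bound is $O(1/k)$. The second square is treated in the same way. The term is therefore $O(\varepsilon/k)$.

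\medskip
In the remaining cases $G$ is simple with minimum degree at least three, so $g\ge v(G)/2+1$. If $g\le5$, then $v(G)\le8$. Six vertices force $G=K_{3,3}$. Seven vertices force $G=K_{3,4}$, which has $g=6$. Eight vertices force $G$ to be the cube. We shall use the following consequence of \eqref{eq:parameters}: for $x\ne y$,
\begin{equation}\label{eq:codegree}
\sum_j|B_{xj}B_{yj}|\le\frac{\lambda+E_{xy}}{k^2}+\frac3n\le\frac4n+\frac{|E_{xy}|}{k^2}.
\end{equation}
The same bound holds for $B_D$ with $E=0$.

\medskip\noindent\emph{Case 4: $g\ge6$.}
Choose a vertex $w$ such that $G-w$ is connected. Let $d$ be its degree and let $u,v$ be two of its neighbors. The maps with $\varphi(u)=\varphi(v)$ correspond to a diagram covered by Case~1. For the other maps, sum over the image of $w$ using \eqref{eq:codegree}. Since $g(G-w)=g-d+1$, \eqref{eq:pinned} bounds their contribution by
\[
O\Bigl(k^{2-d}\Bigl(k^{-(g-d+1)}+k^{-2}k^{-(g-d+2)}\sum_{x,y}|E_{xy}|\Bigr)\Bigr)
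=O(k^{1-g}+\varepsilon k^{2-g}).
\]
This bound holds for both matrices, and it is $o(\varepsilon)$ by \eqref{eq:integrality}.

\medskip\noindent\emph{Case 5: $G$ is the cube.}
For either matrix, let $T_{xyz}=\sum_jB_{xj}B_{yj}B_{zj}$. Then
\begin{equation}\label{eq:triple}
\sum_zT_{xyz}^2\le\|B\|^2\sum_jB_{xj}^2B_{yj}^2 .
\end{equation}
By Cauchy--Schwarz,
\[
|\hom(G,B)|=\Bigl|\sum_{x,y,z,z'}T_{xyz}T_{xyz'}T_{xzz'}T_{yzz'}\Bigr|
\le\sum_{x,y}\Bigl(\sum_zT_{xyz}^2\Bigr)^2=\hom(G^*,B).
\]
Here $G^*$ is a diagram with twelve edges that is covered by Case~3. For the design, \eqref{eq:codegree} and $\|B_D\|^2\le1/k$ show that \eqref{eq:triple} is $O(1/(nk^3))$ when $x\ne y$. It is $O(k^{-4})$ when $x=y$. Hence
\[
\hom(G^*,B_D)=O(k^{-6}+nk^{-8})=o(\varepsilon).
\]
By Case~3, also $\hom(G^*,B)=o(\varepsilon)$. Thus $\Delta(G)=o(\varepsilon)$.

\medskip\noindent\emph{Case 6: $G=K_{3,3}$.}
Write $T$ and $T^D$ for the triple sums of $B$ and $B_D$. Let $\sum'$ denote summation over ordered triples of distinct rows. Triples with a repetition correspond to diagrams with parallel edges. Therefore Cases~1 and~3 give
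\[
\Delta(G)={\sum}'T^3-{\sum}'(T^D)^3+o(\varepsilon),\qquad
{\sum}'T^2=S+o(\varepsilon),
\]
where
\[
S:={\sum}'(T^D)^2\le\sum_{j,j'}(B_D\T B_D)_{jj'}^3\le n\theta^3\le\frac n{k^3}.
\]
Let $p=k/n$ and $\alpha=3p\lambda-2p^2k$, so that $\alpha=O(\lambda)$. Let $\lambda_{xyz}$ be the number of columns in which the distinct rows $x,y,z$ all have a one. Expanding the product gives
\begin{equation}\label{eq:range}
k^3T_{xyz}=\lambda_{xyz}-\alpha-p(E_{xy}+E_{xz}+E_{yz}),
\qquad 0\le\lambda_{xyz}\le\lambda+E_{xy}.
\end{equation}
For the design, the same formula shows that $-\alpha\le k^3T^D_{xyz}\le\lambda-\alpha$.

The right side of \eqref{eq:triple} is at most $2k^{-3}$, so $\sum'|E_{xy}|T_{xyz}^2\le2\varepsilon k$ by \eqref{eq:integrality}. Multiply the lower bound for $T$ by $T^2$ and the upper bound for $T^D$ by $(T^D)^2$. Summing gives
\[
\Delta(G)\ge-\frac{\alpha S}{k^3}-\frac{(\lambda-\alpha)S}{k^3}-o(\varepsilon)
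\ge-\frac{\lambda n}{k^6}-o(\varepsilon)
\ge-\frac\varepsilon8-o(\varepsilon).
\]
The last step uses \eqref{eq:parameters} and \eqref{eq:integrality}. In the same way, the upper bound for $T$ and the lower bound for $T^D$ give $\Delta(G)\le\varepsilon/8+o(\varepsilon)$. This completes the induction.
\end{proof}

\subsection{Completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\per A\le(1+1/(5k^4))\per D$. Since $n\le k^2$, the two assertions of Theorem~\ref{thm:lower} give $\sigma^4=O(n^{-1/21})$. Hence $A$ and $D$ both satisfy \eqref{eq:standing}.

The polynomials $P_A$ and $P_D$ involve a fixed finite set of diagrams. By \eqref{eq:coefficients} and Lemma~\ref{lem:comparison}, uniformly for $|t-1|\le\eta$,
\[
P_A(t)-P_D(t)\ge\Bigl(\frac{t^4}4-\frac{16}9\cdot\frac{t^9}8-o(1)\Bigr)\varepsilon
=\Bigl(\frac1{36}-o(1)\Bigr)\varepsilon .
\]
The random variable in \eqref{eq:window} is the same for both matrices. Using \eqref{eq:integrality} and $k\le n$, we conclude that
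\[
\log\frac{\per A}{\per D}\ge\Bigl(\frac1{36}-o(1)\Bigr)\varepsilon-O(n^{-10})
\ge\Bigl(\frac29-o(1)\Bigr)\frac1{k^4}>\frac1{5k^4}.
\]
This contradiction proves the theorem.
\end{proof}

\section{Concluding remarks}

We have proved the conjectures of Ryser and Minc for all sufficiently large orders, with no restriction on the line sum. We have not computed the threshold, which is very large, and our argument does not settle the finitely many remaining orders.

Theorem~\ref{thm:main} does not say which design has the least permanent when several have the same parameters. The proof of Lemma~\ref{lem:comparison} suggests that the third moment of the triple intersection numbers is the first statistic to examine. For projective planes this moment is determined by the order, so larger clusters would be needed.

\end{document}
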